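\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\zz}{\mathbf{z}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Weak Approximation in Seven Variables]{Weak Approximation at All Places for Cubic Hypersurfaces in Seven Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth cubic hypersurface of dimension at least 5 over a number field satisfies weak approximation as soon as it has a rational point. No place is excluded. In particular, when the real locus is disconnected, the rational points are dense in both components. The same holds for the smooth locus when the singularities have codimension at least 6. The proof uses zero-cycles on conic bundles in place of the circle method.
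\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field, with completions $k_\nu$. A smooth $k$-variety $X$ is said to satisfy \emph{weak approximation} if $X(k)$ is non-empty and dense in $\prod_{\nu\in S}X(k_\nu)$ for every finite set $S$ of places. For a singular variety $Y$ one asks this of the smooth locus $Y_{sm}$.

A smooth quadric with a rational point is a rational variety, and so has this property. A smooth cubic hypersurface of dimension at least 2 with a rational point is unirational \cite{Kollar}, but that is not enough. The real locus of a cubic may have two components, one of which is a convex \emph{oval}. The real points of a rational parametrisation fall in a single component, and no chord or tangent construction leads from the other component to the oval. Indeed, Swinnerton-Dyer \cite{SD62} found a cubic surface over $\QQ$ with rational points on only one of its two components. His example is explained by the Brauer--Manin obstruction.

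Let $Y\subset\PP^{n-1}_k$ be a non-conical cubic hypersurface with $n\geq5$, whose singular locus is empty or of codimension at least 4. Then there is no such obstruction (see Colliot-Th\'el\`ene's appendix to \cite{Browning}). So Colliot-Th\'el\`ene's conjecture \cite{CT} predicts that weak approximation for $Y_{sm}$ follows from the existence of one rational point.

We recall what is known. The circle method gives weak approximation for smooth $Y$ with $n\geq17$ (Skinner \cite{Skinner}), and over $\QQ$ it reaches $n\geq9$ (Hooley \cite{Hooley}). Swarbrick Jones \cite{SJ} treated all geometrically integral non-conical $Y$ with $n\geq19$. Among geometric results, Harari \cite{Harari} dealt with smooth $Y$ containing a rational line, for $n\geq5$. Such a line exists if $n\geq23$ (Browning, Chan and Rome \cite{BCR}), but need not exist when $n=11$ (Brandes and Dietmann \cite{BD}). Colliot-Th\'el\`ene and Salberger \cite{CTS} treated cubics with three conjugate singular points. By chord and tangent arguments, Swinnerton-Dyer \cite{SD01} obtained approximation on cubic surfaces at most places of good reduction, and Tian and Zhang \cite{TZ} obtained weak approximation for smooth $Y$ with $n\geq12$ over totally imaginary fields.

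Our result confirms the prediction for all smooth cubics in seven or more variables, with no condition on the field or on the places.

\begin{theorem}\label{main}
Let $Y\subset\PP^{n-1}_k$ be a cubic hypersurface with $n\geq7$, whose singular locus is empty or of codimension at least $6$ in $Y$. If $Y_{sm}(k)\neq\emptyset$, then $Y_{sm}$ satisfies weak approximation.
\end{theorem}

By Browning and Vishe \cite{BV}, a smooth cubic with $n\geq10$ always has a rational point. Hence all such cubics satisfy weak approximation, over every number field. (Over $\QQ$, a point exists for $n\geq 10$ even without smoothness \cite{BBGW}.)

The main difficulty lies at the real places. There the theorem says that a rational point anywhere on $Y_{sm}$ forces rational points on the oval. We do not prove the Hasse principle, and we leave open the cases $n=5,6$, as well as singular loci of codimension 4 or 5.

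\section{Structure of the Proof}

We first reduce to smooth cubics in $\PP^6$. A general $\PP^6$ through a given point of $Y_{sm}(k)$ misses the singular locus, and cuts out a smooth section by Bertini's theorem. Let points $x_\nu\in Y_{sm}(k_\nu)$ be given for $\nu\in S$. After a small perturbation, each $x_\nu$ lies on such a section defined over $k_\nu$. Weak approximation on a Grassmannian then gives one section over $k$ which passes close to all the $x_\nu$.

So from now on $X\subset\PP^6_k$ is a smooth cubic $F=0$ with $X(k)\neq\emptyset$, and $S$ contains the archimedean places. We use the same letter for a form and its symmetric polarisation, so that $F(x)=F(x,x,x)$. The tangent hyperplane at $x$ is $T_x$. The Gauss map $x\mapsto T_x$ is finite. For general $x$, the only singularity of $X\cap T_x$ is an ordinary double point at $x$ (see \cite{Huy}). Here and below, `general' means outside a proper Zariski closed subset. On a smooth variety over a local field, general points are dense. A \emph{quadratic tower} is a field extension obtained by finitely many quadratic steps.

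Let $\nu$ be real. Exactly one component $X(k_\nu)^0$ of $X(k_\nu)$ is non-zero in $H_5(\PP^6(\RR),\ZZ/2)$. It meets every real line, and so contains every real line of $X$. Any other component meets a line an even number of times. By B\'ezout's theorem there is at most one such component, the oval. Put $\xi_\nu=0$ on $X(k_\nu)^0$ and $\xi_\nu=1\in\ZZ/2$ on the oval. At all other places put $X(k_\nu)^0=X(k_\nu)$ and $\xi_\nu=0$. Taking the third point on a rational tangent line, we find and fix a point $o\in X(k)$ with $\xi_\nu(o)=0$ for all $\nu$.

The first lemma deals with everything except the ovals.

\begin{lemma}\label{finite}
The closure of $X(k)$ in $\prod_{\nu\in S}X(k_\nu)$ contains $\prod_{\nu\in S}X(k_\nu)^0$.
\end{lemma}

To reach an oval we shall map a conic bundle to $X$. By a \emph{conic bundle} over a number field $K$ we mean a smooth projective surface $W$ with a morphism $\tau\colon W\to\PP^1_K$ whose generic fibre is a conic. Let $r(W)$ be the degree of the ramification divisor of the associated quaternion algebra over $K(\tau)$. For our surfaces we shall only know that $r(W)\leq6$, and rational points are not understood in this generality. However, quadratic points are good enough, since on $X$ they span rational chords.

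Let $z$ be a zero-cycle on $W$ and $w$ a real place. The \emph{parity} of $z$ on a component of $W(K_w)$ is the number of real points of $z$ in that component, counted with multiplicity, modulo 2.

\begin{lemma}\label{conic}
Let $W$ be a conic bundle over $K$ with $r(W)\leq7$, and let $w$ be a real place. Suppose that each element of $\Br W$ takes the same value at $P_1,P_2\in W(K_w)$. Then some sum of closed points of degree at most $2$ has the same parities as $P_1+P_2$ at $w$, and has all parities even at the other real places.
\end{lemma}

This follows from Salberger's theorem on zero-cycles and the Riemann--Roch theorem. The heart of the paper is the construction of $W$.

\begin{lemma}\label{construct}
Suppose that $X(k_\nu)$ has an oval. Then there are a quadratic tower $K/k$, a real place $w\mid\nu$, data $W,P_1,P_2$ as in Lemma \ref{conic}, and a morphism $W\to X_K$ which sends exactly one of $P_1,P_2$ to the oval.
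\end{lemma}

Projection from a point makes $X$ a double cover of $\PP^5$, and $W$ will be the preimage of a quadric cone having high contact with the branch locus. In seven variables the contact conditions can be solved using only square roots. The resulting family of surfaces degenerates to linear sections of $X$ through a real line. These are not available over a quadratic tower, but they visibly meet the oval, and they allow us to control the Brauer group.

We now deduce Theorem \ref{main}. Let $K'/K$ be a quadratic extension of number fields containing $k$, and let $P\in X(K')$. Then there is $Q\in X(K)$ with
\begin{equation}\label{trace}
\xi_w(Q)=\sum_{w'\mid w}\xi_{w'}(P)\qquad\text{for all }w.
\end{equation}
Indeed, if $P$ and its conjugate span a line not contained in $X$, we take the third point on it. Otherwise the sums vanish, and we take $o$. In the same way, the vectors $(\xi_\nu(Q))_\nu$ with $Q\in X(k)$ form a group. Apply Lemmas \ref{construct} and \ref{conic}, map the resulting points to $X$, and descend to $k$ by \eqref{trace}. We find that for each oval, this group contains the vector supported at that place alone.

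Given $(x_\nu)\in\prod_{\nu\in S}X(k_\nu)$, we may therefore choose $Q\in X(k)$ with $\xi_\nu(Q)=\xi_\nu(x_\nu)$ for all $\nu\in S$. Taking the $x_\nu$ general, let $y_\nu$ be the third point of $X$ on the line $Qx_\nu$. Then $y_\nu\in X(k_\nu)^0$, so by Lemma \ref{finite} some $y\in X(k)$ is close to all the $y_\nu$. The third point on $Qy$ is close to all the $x_\nu$, as required.

\section{Proof of Lemma 1}

The use of chords and tangents in this section goes back to \cite{SD01}, and the use of quadratic extensions to \cite{TZ}. We supplement them with rational cubic curves tangent to $X$ along a closed point. Similar residual constructions occur in the work of Coray \cite{Coray} and of Alexeev and Schreieder \cite{AS}.

Let $E$ be a local field containing $k$. Call a triple in $X(E)$ \emph{transversal} if it consists of three distinct points on a line not contained in $X$. We then write the third point as $x\circ y$. Call a triple \emph{collinear} if it is a limit of transversal triples. By compactness, every pair extends to a collinear triple. Any divisor $x+y+z$ of $E$-points cut out by a line is collinear, as one sees in a smooth plane section containing the line. If $E$ is non-archimedean, then $(x,x,x)$ is always collinear. To see this we may take $x$ general. The tangent cone to $X\cap T_x$ at $x$ is then a quadric of rank 5, which is isotropic, and a general line in it cuts out $3x$.

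For a number field $K\supset k$, let $\Omega(K)$ be the closure of $X(K)$ in $\prod_w X(K_w)$. Throughout this section $w$ runs over the places above $S$. Collinearity in this product is defined place by place.

\begin{lemma}\label{omega}
The set $\Omega(K)$ is open, and if it contains two members of a collinear triple then it contains the third. Suppose that $K'/K$ is quadratic and split at every $w$. If $(\xx,\yy)\in\Omega(K')$ and $(\xx,\yy,\zz)$ is collinear, then $\zz\in\Omega(K)$.
\end{lemma}

\begin{proof}
Let $\psi\colon\AAA^m\dashrightarrow X$ be a dominant map over $k$, and let $\xx\in\Omega(K)$. Put $y_0=\psi(t_0)$ for a general $t_0\in k^m$. By weak approximation on $\AAA^m$, the set $\Omega(K)$ contains a neighbourhood of $y_0$. The map $\yy\mapsto(\xx\circ y_0)\circ\yy$ preserves $\Omega(K)$ and carries this onto a neighbourhood of $\xx$. This proves openness. In the other two assertions we may therefore assume that the triples are transversal. They then follow from the continuity of $\circ$, applied to two $K$-points or to a $K'$-point and its conjugate.
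\end{proof}

Let $\cR_w$ be the set of $x\in X(K_w)$ such that the point with coordinate $x$ at $w$, and $o$ elsewhere, belongs to $\Omega(K)$. It is open and closed. Since $\Omega(K)$ is open and closed, an archimedean coordinate of any of its points may be moved freely within its component. In particular $\cR_w\supset X(K_w)^0$ if $w$ is archimedean. Using the triple $(o,o,o)$ at the other finite places, we see from Lemma \ref{omega} that every $\cR_w$ is closed under collinearity. Moreover,
\begin{equation}\label{subst}
\begin{gathered}
\text{if $\xx\in\Omega(K)$ and $x_w\in\cR_w$, then $\xx$ remains in $\Omega(K)$}\\
\text{when $x_w$ is replaced by any $y\in\cR_w$.}
\end{gathered}
\end{equation}
Indeed, choose collinear triples $(x_w,o,z)$ and $(z,y',y)$. Apply Lemma \ref{omega} to $\xx$ and $o$, and then to the result and the point which is $y'$ at $w$ and $o$ elsewhere.

Now fix a finite place $\nu\in S$. For a finite extension $E/k_\nu$, let $\cR(E)$ be the set of $x\in X(E)$ which lie in $\cR_w$ for every $K$, every $w\mid\nu$ and every $k_\nu$-embedding $E\to K_w$. This set is closed, is closed under collinearity, and grows with $E$. It contains a neighbourhood of $o$, by weak approximation for the parameter $t$ in $(o\circ y_0)\circ\psi(t)$. It is therefore open, by the argument of Lemma \ref{omega}. In view of \eqref{subst}, Lemma \ref{finite} will follow if we show that $\cR(k_\nu)=X(k_\nu)$.

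\begin{lemma}\label{tangent}
\begin{enumerate}
\item Let $x,z\in X(E)$ with $z\in T_x$ and $T_z\neq T_x$. Then $x\in\cR(E)$ if and only if $z\in\cR(E)$.
\item If $E'/E$ is quadratic, then $\cR(E')\cap X(E)=\cR(E)$.
\item If $X$ contains a line over $E$, then $\cR(E)=X(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $T_x$ meets $X$ transversally at $z$, each $x_1$ near $x$ has a point $z_1\in X\cap T_{x_1}$ near $z$. The triples $(x_1,x_1,z_1)$ are collinear, since the general ones are. This gives one implication.

Conversely, let $z\in\cR(E)$, and let $E\to K_w$ be given. Choose a collinear triple $(o,x,x')$ at $w$, and a collinear triple $(o,o,\ast)$ at each other place $w_1$. Approximate these by transversal triples. Then approximate their first members by one $K$-point, and their lines by one $K$-line through it. The two residual points have coordinates $x_1,x_1'$ near $x,x'$ at $w$, and coordinates in $\cR_{w_1}$ at each $w_1$. If they are defined over $K$, then $x_1\in\cR_w$ by \eqref{subst}.

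Otherwise they define a point $P\in X(K')$, where $K'/K$ is quadratic and split above $S$. Apply Lemma \ref{omega} to the pair $(P,P)$. We obtain a point of $\Omega(K')$ with coordinates $z_1,x_1'$ above $w$, and coordinates in $\cR_{w_1}$ above each $w_1$. By the last part of that lemma and \eqref{subst}, a point collinear with $z_1$ and $x_1'$ lies in $\cR_w$. As $z_1\in\cR_w$, we get $x_1'\in\cR_w$, and so again $x_1\in\cR_w$. In the limit, $x\in\cR_w$.

(2) Let $x\in\cR(E')\cap X(E)$. We may take $x$ general. Let $z$ be the third point on a general tangent line at $x$ over $E$. By (1), it is enough to show that $z\in\cR_w$ for each $E\to K_w$. This is clear if $E'$ embeds in $K_w$ over $E$. If not, choose a quadratic extension $K'/K$ with completion $E'\otimes_EK_w$ at $w$, and split at the other places above $S$. There are points over this completion, arbitrarily near $x$, whose chords to their conjugates are arbitrarily near the tangent line. Approximate such a point, and $o$ at the other places, by a $K'$-point. The third point on its chord, together with \eqref{subst}, shows that $z\in\cR_w$.

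(3) The Gauss map is not constant on the line $\ell$. So by (1), either all or none of $\ell(E)$ lies in $\cR(E)$. For general $x$, part (1) also applies to $x$ and $T_x\cap\ell$. As $\cR(E)$ is open, closed and non-empty, the result follows.
\end{proof}

Let $C$ be a smooth plane section of $X$ over $E$, and take a point of $C(E)\cap\cR(E)$ as origin. Then $G=C(E)\cap\cR(E)$ is a subgroup which contains the sum of any line section. By Lemma \ref{tangent}(1), if $2y\in G$ with $y\in C(E)$, then $y\in G$.

\begin{lemma}\label{cubic}
Suppose that $L/E$ is a cubic field extension with $\cR(L)=X(L)$.
\begin{enumerate}
\item For $C$ and $G$ as above, $\Tr_{L/E}C(L)\subset G$.
\item Let $\gamma\in E[t]^7$ be of degree $3$ and parametrise a twisted cubic on $X$. Suppose that the map $\gamma\mapsto F(\gamma)$, from vectors of degree at most $3$ to polynomials of degree at most $9$, is a submersion at $\gamma$. If $\gamma(\PP^1(E))$ meets $\cR(E)$, then it is contained in $\cR(E)$.
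\end{enumerate}
\end{lemma}

\begin{proof}
Take zeros $P_1,P_2,P_3,y$ of $F$ and distinct scalars $\theta_1,\theta_2,\theta_3$. Put $p(t)=\prod(t-\theta_i)$ and $a_{ij}=F(P_i,P_i,P_j)$. Consider the curve
\[
\eta(t)=p(t)\Big(y+\sum_i\frac{\lambda_iP_i}{t-\theta_i}\Big),\qquad\text{where}\quad F(P_i,P_i,y)+\sum_{j\neq i}\frac{a_{ij}\lambda_j}{\theta_i-\theta_j}=0
\]
for each $i$. These linear equations say that $\eta$ is tangent to $X$ at the $P_i$. They have a unique solution if
\begin{equation}\label{det}
a_{12}a_{23}a_{31}\neq a_{21}a_{32}a_{13}.
\end{equation}
Then $F(\eta)=p^2\rho$ with $\deg\rho\leq2$. Call the data \emph{admissible} if \eqref{det} holds, and the two roots of $\rho$ on $\PP^1$ give distinct points on a line not contained in $X$. Let $\Phi$ be the third point on that line. It is a rational function of the data, symmetric in the pairs $(P_i,\theta_i)$.

General data on a smooth plane section $C$ are admissible, and
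\begin{equation}\label{plane}
\Phi\sim2(P_1+P_2+P_3)+y-2H
\end{equation}
on $C$, where $H$ is a line section. To see this, note that \eqref{det} holds when $P_1,P_3$ are general and $P_2$ is the third point on the tangent at $P_1$. The $\lambda_i$ are not all zero, so by symmetry none vanishes for general data. Thus $\eta$ is not constant, and $\rho\neq0$ as $C$ has genus one. A base point of $\eta$ would be a triple root of $\rho$, so there is none. The two residual points therefore have sum $3H-2\sum P_i-y$. They are distinct in general, since multiplication by 2 on $C$ has no section. This proves \eqref{plane}.

We claim that $\Phi\in\cR(E)$ whenever the data are admissible, $y\in\cR(E)$, and the $(P_i,\theta_i)$ are the conjugates of a point of $X(L)\times L$. Let $E\to K_w$ be given. If $L$ embeds in $K_w$ over $E$, then $\Phi\in\cR(L)\subset\cR_w$. Otherwise choose a cubic extension $K'/K$ with completion $L\otimes_EK_w$ at $w$, and split at the other places $w_1$ above $S$. At each $w_1$ choose admissible data on a plane section through $o$, with the $P_i$ and $y$ near $o$. By \eqref{plane}, their $\Phi$ lies in $\cR_{w_1}$. All these data can be approximated by a single element of $X(K')\times K'\times X(K)$, for which $\Phi\in X(K)$. The claim follows from \eqref{subst}.

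The claim and \eqref{plane} show that $2\Tr P\in G$ for general $P\in C(L)$. This gives (1).

For (2), suppose that $\gamma(\infty)\in\cR(E)$, and let $t_1\in E$. Small changes in $\gamma$ and $t_1$ are harmless. The family of twisted cubics on $X$ is irreducible, by Coskun and Starr \cite{CS}, and it is smooth at $\gamma$. So we may assume that the span of $\gamma$ cuts out a smooth surface. Then $F(\gamma(s),\gamma(s),\gamma(t))/(s-t)^2$ has bidegree $(4,1)$ and no factor in $s$ alone, so it is irreducible. By unique factorisation, \eqref{det} holds for $P_i=\gamma(\theta_i)$ and general $\theta\in L$.

Choose a general $t_2\in E$ near $\infty$. For small $\varepsilon\neq0$ there is $\eta$ near $\gamma$ with
\[
F(\eta)=\varepsilon p(t)^2(t-t_1)(t-t_2).
\]
The data $(\eta(\theta_i),\theta_i)$, $y=\eta(\infty)$ are admissible, and the curve attached to them is $\eta$. So $\eta(t_1)\circ\eta(t_2)\in\cR(E)$. Since $\eta(t_2)\in\cR(E)$, we get $\eta(t_1)\in\cR(E)$, and in the limit $\gamma(t_1)\in\cR(E)$.
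\end{proof}

Suppose now that $\cR(k_\nu)\neq X(k_\nu)$. Choose general points $x_1\in\cR(k_\nu)$ and $x_2\in X(k_\nu)\setminus\cR(k_\nu)$. Let $U$ be the 5-dimensional vector space underlying $T_{x_1}\cap T_{x_2}$. After scaling $F$ and $x_1$, we have
\[
F(\alpha x_1+\beta x_2+y)=\alpha\beta\big(\alpha+\beta+m(y)\big)+\alpha q_1(y)+\beta q_2(y)+c(y)
\]
for $y\in U$. Here $m$ is linear, the $q_i$ are quadratic and $c$ is cubic. By Lemma \ref{tangent}(1), $c$ is anisotropic. (For $n\geq12$ this is already impossible; compare Madore \cite{Madore}.)

Let $M$ be the union of the quadratic towers over $k_\nu$. Its value group is $\ZZ[1/2]$, and its residue field $\kappa$ is infinite. The form $c$ stays anisotropic over $M$, so the Newton polygon of any of its binary restrictions is a straight line. Hence $\|y\|=|c(y)|^{1/3}$ is an ultrametric norm on $U_M$. We shall use the following remark, valid because the value group is dense and $\kappa$ is infinite. If a cubic form over $M$ is bounded by the cube of a norm, then in any basis each coefficient is bounded by the corresponding product of norms.

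Let $\pi$ be a uniformiser of $k_\nu$. An orthogonal basis for $\|\cdot\|$ gives the classical decomposition $U=U_0\oplus U_1\oplus U_2$, where $c$ has valuation $j$ on the basis vectors of $U_j$. The reduction $\bar c_j$ of $\pi^{-j}c|_{U_j}$ is anisotropic over a finite field. So $\dim U_j\leq3$, and $\bar c_j$ is a constant times a product of three conjugate linear forms which span the dual space.

Let $L/k_\nu$ be the unramified cubic extension.

\begin{lemma}\label{line}
For every finite extension $E/k_\nu$ we have $\cR(LE)=X(LE)$.
\end{lemma}

\begin{proof}
A common zero of $q_1$ and $c$ gives a line on $X$ through $x_1$. By Lemma \ref{tangent}, it suffices to find one over an extension of $L$ of degree at most 2.

If $\dim U_j=3$ for some $j$, there is a common zero in $\PP(U_j)$ of degree at most 6. Its field contains $L$, because $\bar c_j$ has a zero over its residue field.

Otherwise $\dim U_i=\dim U_j=2$ for some $i\neq j$. Divide their bases by $\pi^{i/3}$ and $\pi^{j/3}$. The surface $c=0$ in $\PP(U_i\oplus U_j)$ then has reduction $\bar c_i+\bar c_j=0$. This is smooth along the line joining a zero of $\bar c_i$ to a zero of $\bar c_j$. That line has normal bundle $\mathcal O(-1)$, so it lifts uniquely, and by uniqueness the lift is defined over $L$. We take a zero of $q_1$ on it.
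\end{proof}

Thus Lemma \ref{cubic} applies over every quadratic tower $E/k_\nu$. Let $\cR\subset X(M)$ be the union of the corresponding sets $\cR(E)$. By Lemma \ref{tangent}(2), $x_2\notin\cR$. Let $C$ be a smooth plane section over $M$ with origin in $\cR$, and put $G=C(M)\cap\cR$. Choose any basis of the plane in which $F$ is integral. Then for $y,y'\in C(M)$,
\begin{equation}\label{neron}
\begin{gathered}
\text{if $y$ and $y'$ reduce to smooth points of the same}\\
\text{geometric component, then $y-y'\in G$.}
\end{gathered}
\end{equation}
Indeed, over a field of definition $E$, the N\'eron mapping property places $y-y'$ in the identity component of the N\'eron model. By Lang's theorem and Hensel's lemma it is a trace from $LE$, so Lemma \ref{cubic}(1) applies.

\begin{lemma}\label{dichotomy}
Each non-zero $y\in U_M$ satisfies one of the following.
\begin{itemize}
\item[(A)] $\|y\|\notin|M^*|$, $\ |m(y)|<\|y\|$, and $|q_i(y)|<\|y\|^2$ for $i=1,2$.
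\item[(B)] $\|y\|<|m(y)|$, and $|q_i(y)|<|m(y)|^2$ for $i=1,2$.
\end{itemize}
\end{lemma}

\begin{proof}
Both conditions are locally constant, so we may assume that the plane $\langle x_1,x_2,y\rangle$ cuts out a smooth curve. Let $x_3=x_1\circ x_2$, and take $x_1$ as origin. Since $x_2+x_3\in G$ and $2x_2\notin G$, the three points $x_i$ are distinct modulo $G$.

Consider the largest of $|m(y)|$, $|q_i(y)|^{1/2}$ and $\|y\|$. If it is not in $|M^*|$, then (A) holds. Otherwise we scale $y$ to make it 1. The $x_i$ then reduce to smooth points, which lie on different components by \eqref{neron}. So the reduction is a product of three linear factors. In the affine coordinates $\alpha,\beta$ it has no terms in $\alpha^2$ or $\beta^2$. It is therefore $\alpha\beta(\alpha+\beta+\bar m)$, and (B) holds.
\end{proof}

It follows that $|F|\leq N^3$, where $N$ is the norm
\[
N(\alpha x_1+\beta x_2+y)=\max(|\alpha|,|\beta|,|m(y)|,\|y\|).
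\]
We shall contradict Lemma \ref{cubic}(2). Let $\varpi$ be a cube root of $\pi$ or of $\pi^2$. We restrict $F$ to a subspace with a basis of vectors $\varpi^{-j}e$, where $e\in M^7$ and $N(e)=|\varpi|^j$. We give the corresponding coordinate weight $j\in\{0,1,2\}$. Then $F$ is integral, and only monomials of weight divisible by 3 survive in its reduction $\bar F$. We first find a twisted cubic on $\bar F=0$.

\medskip
\textbf{Case 1:} (A) holds for every $y$. Then $U_0=0$, and $\dim U_j=3$ for $j=1$ or $2$. Take $\varpi^3=\pi^j$. We use $x_1,x_2$ in weight 0, the space $U_j$ in weight 1, and one vector of $U_{3-j}$ in weight 2. This gives
\[
\bar F=\alpha\beta(\alpha+\beta)+\big(\alpha m_1(u)+\beta m_2(u)\big)z+g(u)+hz^3 .
\]
Here $h\neq0$, the $m_i$ are linear, and $g=l_1l_2l_3$ with the $l_i$ independent and conjugate over $\kappa$. Consider the curve $(1,\lambda t^3,tu,st^2)$. It lies on $\bar F=0$ if $\lambda=-g(u)-sm_1(u)$ and
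\begin{equation}\label{hyp}
(g+sm_1)(g+sm_3)+hs^3=0,\qquad m_3=m_1-m_2 .
\end{equation}

This hypersurface in $(u,s)$ is geometrically irreducible. For otherwise it has a root $s$ which is a quadratic form dividing $g^2$, say $al_1^2$ or $al_2l_3$. In the first case we divide by $l_1^2$ and get a contradiction modulo $l_1$. In the second case $(l_1+am_1)(l_1+am_3)=-ha^3l_2l_3$. Then $m_1$ is a non-zero combination of only two of the $l_i$, which is impossible for a form over $\kappa$.

Let $u_0\neq0$ be a common zero of $m_1$ and $m_2$. The derivative of $g$ in the direction $u_0$ is a non-zero form. By the Lang--Weil estimate, \eqref{hyp} has a $\kappa$-point at which this derivative and $s$ are non-zero. Then $\lambda\neq0$ too. Along the curve, the derivatives of $\bar F$ with respect to $\beta$, $u_0$ and $\alpha$ are non-zero multiples of
\[
1+\ast t^3,\qquad t^2,\qquad\ast t^3+t^6,
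\]
where $\ast$ denotes a constant. We put $y_i=x_i$ for $i=1,2$.

\medskip
\textbf{Case 2:} (B) holds for some $y$. We may take $y$ general, with $m(y)=1$. All non-zero vectors of the 4-dimensional space $\ker m$ satisfy (A). Decomposing it as we did $U$, we see that $c$ takes on it both valuations 1 and 2. Take $\varpi^3=\pi$, and use $x_1,x_2,y$ together with two such vectors. In suitable coordinates,
\[
\bar F=\alpha\beta\zeta+(m_1\alpha+m_2\beta+m_3\zeta)uz+gu^3+hz^3
\]
with constants $m_i,g,h$ and $gh\neq0$. The points $x_1,x_2$ have $(\alpha,\beta,\zeta)=(1,0,1)$ and $(0,1,1)$. The curve $(a,bt^3,c_0+c_1t^3,t,t^2)$ lies on $\bar F=0$ if
\[
(ab+m_3)c_0=-g-m_1a,\qquad(ab+m_3)c_1=-h-m_2b .
\]
For general $a,b\in\kappa$ this determines non-zero $c_0,c_1$. The derivatives with respect to $\beta,\zeta,\alpha$ are then non-zero multiples of
\[
1+\ast t^3,\qquad t^3,\qquad\ast t^3+t^6 .
\]
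Lift $(a,0,c_0)$ and $(0,b,c_1)$ to points $y_1,y_2\in X(M)$ in the plane $\langle x_1,x_2,y\rangle$. By \eqref{neron}, $y_1\in\cR$ and $y_2\notin\cR$.

\medskip
In both cases the three derivatives, multiplied by polynomials of degree at most 3, span all polynomials of degree at most 9. Also, the curve is the reduction of $\gamma_0(t/\varpi)$ for some $\gamma_0$ over a quadratic tower $E$. Newton's method, applied to ten of the coefficients, therefore converges to a twisted cubic $\gamma(t/\varpi)$ on $X$ with the same reduction. The method commutes with rescaling the unknowns and the equations by powers of $\varpi$, so $\gamma$ is defined over $E$. It satisfies the submersion hypothesis of Lemma \ref{cubic}(2).

The points $\gamma(0)$ and $\gamma(\infty)$ are represented by vectors $y_i'=y_i+\varepsilon\delta_i$ over $M$, with $|\varepsilon|<1$ and $N(\delta_i)\leq1$. The form $F$ is integral in the basis $y_1,y_2,\delta_i$. The points $y_i$ and $y_i'$ have the same reduction there, which is smooth because $F$ has separable reduction on $\langle y_1,y_2\rangle$. After moving $y_i'$ slightly, to make the plane section smooth, we may apply \eqref{neron}. Hence $\gamma(0)\in\cR$ and $\gamma(\infty)\notin\cR$. This contradiction proves Lemma \ref{finite}.

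\section{Proof of Lemma 2}

We use the following theorem of Salberger \cite{Salberger}. For a conic bundle $W$ over a number field $K$, the sequence
\[
A_0(W)\longrightarrow\bigoplus_wA_0(W_{K_w})\longrightarrow\operatorname{Hom}(\Br W,\QQ/\ZZ)
\]
is exact. Here $A_0$ is the Chow group of zero-cycles of degree zero, and $w$ runs over all places. The reduction to degree 2 which follows is a variant of an argument of Colliot-Th\'el\`ene and Coray \cite{CTC}.

Let $D$ be the quaternion algebra over $K(\tau)$ attached to $W$. If $D$ is split, then $W(K_w)$ is connected and the empty sum will do. So suppose that $D$ is a division algebra. Blowing down changes neither the Brauer group nor the set of real components, and closed points lift through a blow-up with the same residue field. We may therefore assume that $W$ is relatively minimal. Its singular fibres are then pairs of conjugate lines, lying over the ramification points of $D$. At each real place, the components of $W$ correspond to the maximal closed arcs of $\PP^1(\RR)$ over which the fibres have real points. (The whole circle is allowed as an arc.)

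By Salberger's theorem there is a zero-cycle $z$ of degree zero which is rationally equivalent to $P_1-P_2$ at $w$, and to $0$ elsewhere. Parities are invariant under rational equivalence \cite{CTI}, so $z$ has the parities we want. We may move $z$ into the smooth fibres. Let $Z$ be the sum of the closed points of $\PP^1$ which have odd coefficient in $\tau_*z$. Its degree is even, say $2N$. The parity of $z$ on a component is that of $Z$ on the corresponding arc. The fibre over each point of $Z$ has a point of odd degree, so $D$ splits there.

Let $\Lambda$ be a sheaf of maximal orders in $D$ over $\PP^1$. It is a vector bundle of rank 4. Its degree is $-r(W)$, since the discriminant of the reduced trace form is twice the ramification divisor. At each point of $Z$ the fibre of $\Lambda$ is a matrix algebra, and we choose in it a two-dimensional left ideal. The sections with values in these ideals form a subsheaf $I$ of degree $-r(W)-4N$. By Riemann--Roch,
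\[
\chi\big(I(N+1)\big)=8-r(W)>0 .
\]
So $I(N+1)$ has a non-zero section. Its reduced norm is a non-zero binary form of degree $2N+2$ which vanishes on $Z$. Write its divisor as $Z+Z'$, with $Z'$ effective of degree 2.

At a real place this form is non-negative outside the arcs, since $D$ specialises there to Hamilton's quaternions. So it has an even number of zeros in each arc, and $Z'$ has the same parities as $Z$. At a point where $D$ is unramified and does not split, a reduced norm vanishes to even order. Hence at each point $t$ of odd multiplicity in $Z'$, the fibre is either a split conic or singular. In both cases it has a $K(t)$-point. The sum of these points, one for each $t$, proves Lemma \ref{conic}.

\section{Proof of Lemma 3}

We identify $k_\nu$ with $\RR$. Let $V\subset k^7$ be the hyperplane where the first coordinate vanishes. For a point $a\in X$ with first coordinate 1, and for $\sigma\in V$, write
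\begin{equation}\label{proj}
F(xa+\sigma)=x^2l(\sigma)+xq(\sigma)+c(\sigma).
\end{equation}
Let $T\subset V$ be the kernel of $l$. It has dimension 5, and $q|_T$ is the second fundamental form at $a$. Its rank is that of the differential of the Gauss map.

We begin with the real configuration at which our family will degenerate.

\begin{lemma}\label{config}
There are a real point $a$ and real vectors $b,f\in T$ with the following properties.
\begin{enumerate}
\item The form $q|_T$ is non-degenerate, and vanishes on $\langle b,f\rangle$.
\item We have $c(\beta b+\varepsilon f)=\varepsilon^2(c_1\beta+c_2\varepsilon)$ with $c_1\neq0$.
\item The forms $q(b,\cdot)$, $q(f,\cdot)$, $c(b,b,\cdot)$ are linearly independent on $T$.
\item Let $\ell'\subset X$ be the line $\langle a,c_2b-c_1f\rangle$. The planes through $\ell'$ whose residual conic is singular form a geometrically integral quintic hypersurface $\mathcal D\subset\PP^4$.
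\end{enumerate}
\end{lemma}

\begin{proof}
For standard facts about lines we refer to \cite{Huy}. The variety of lines on $X$ is smooth and geometrically irreducible of dimension 6. It has a real point, since a real cubic surface contains a real line. So we may take a general real line $\ell$. The forms $F(p,p,\cdot)$ with $p\in\ell$ span a space of dimension 3. Their common kernel $N$ has dimension 4 and contains $\ell$. Each $p\in\ell$ gives a binary quadratic form $Q_p=F(p,\cdot,\cdot)$ on $N/\ell$.

We claim that no $Q_p$ is zero. Suppose that every general line has a point $p$ with $Q_p=0$. Then $N/p$ is an isotropic space of dimension 3 for the second fundamental form at $p$, so that form is degenerate. The lines through $p$ form a variety $\Sigma$ inside the quadric defined by this form. At $\ell$ it is a smooth surface, with tangent plane $\PP(N/p)$. Counting dimensions, the points $p$ fill a divisor of $X$, and for general $p$ in it all tangent planes to $\Sigma$ near $\ell$ lie in the quadric. The Gauss map is generically an immersion on this divisor, so the quadric has rank 4. Away from the vertex, each of its two families of planes is a fibration over $\PP^1$. A surface everywhere tangent to the fibres is contained in a fibre. So $\Sigma$ contains a plane and $X$ contains a $\PP^3$, which is impossible.

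The $Q_p$ therefore form a pencil. For a general real $f\in N$ there is a unique $a\in\ell$ with $Q_a(f)=0$. This point varies with $f$, and $f$ is a simple zero of $Q_a$. In particular $a$ is a general point of $X$. Let $b$ span $\ell\cap V$, and subtract a multiple of $a$ from $f$ so that $f\in V$. Then (1), (2) and (3) hold.

The plane $\langle\ell,f\rangle$ cuts out $2\ell+\ell'$. On a smooth cubic fourfold the map $\ell\mapsto\ell'$ is dominant, by Voisin \cite{Voisin}. Applying this to the hyperplane sections of $X$, we see that $\ell'$ is a general line. A general plane section of $\mathcal D$ is then the discriminant curve of a smooth cubic threefold with a general line. This is a smooth quintic, which proves (4).
\end{proof}

Next we construct the family. Let $a$ vary again. Take $b,u\in T$ and $d\in V$ with $q(b)=0$ and $l(d)=1$, and put $\sigma=b+su+s^2d$. Then $l(\sigma)=s^2$ and $q(\sigma)=sG$, where $G=\sum g_is^i$ and
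\[
g_0=2q(b,u),\quad g_1=q(u)+2q(b,d),\quad g_2=2q(u,d),\quad g_3=q(d).
\]
The discriminant of \eqref{proj} with respect to $x$ is $s^2\Psi$, where $\Psi=G^2-4c(\sigma)$. The first four coefficients of this sextic in $s$ are
\begin{align*}
\Psi_0&=g_0^2-4c(b),\\
\Psi_1&=2g_0g_1-12c(b,b,u),\\
\Psi_2&=2g_0g_2+g_1^2-12c(b,b,d)-12c(b,u,u),\\
\Psi_3&=2g_0g_3+2g_1g_2-24c(b,u,d)-4c(u).
\end{align*}
Let $e\in T$ satisfy $q(e)=q(b,e)=0$. Replacing $d$ by $d+\tau e$ changes $\Psi$ into
\begin{equation}\label{expand}
\Psi+s^2\tau\,\Theta(e)+s^4\tau^2\Big(\frac{4q(\sigma,e)^2}{s^2}-12c(\sigma,e,e)\Big)-4s^6\tau^3c(e).
\end{equation}
Here $\Theta(e)=4Gq(\sigma,e)/s-12c(\sigma,\sigma,e)$ is a quartic in $s$, with first coefficients
\begin{align*}
\Theta_0(e)&=4g_0q(u,e)-12c(b,b,e),\\
\Theta_1(e)&=4g_0q(d,e)+4g_1q(u,e)-24c(b,u,e).
\end{align*}
We want \eqref{expand} to be divisible by $s^4$. Note that if $\Psi_0=\Psi_1=0$, then
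\begin{equation}\label{thetab}
\Theta_0(b)=-g_0^2,\qquad\Theta_1(b)=-2g_0q(u).
\end{equation}

Let $\cP$ be the $k$-scheme of tuples $(a,b,u,d,f)$, with $a,b,u,d$ as above and $f\in T$, defined by
\begin{gather*}
q(b)=q(b,f)=q(f)=0,\qquad\Psi_0=\Psi_1=\Psi_2=\Psi_3=0,\\
J:=g_0\Theta_1(f)-2q(u)\Theta_0(f)=0 .
\end{gather*}
We also require that $q|_T$ be non-degenerate, that $b$ and $f$ be independent, and that $\Theta_1(f)\neq0$. For $p\in\cP$ we put
\[
e=b+\frac{2g_0q(u)}{\Theta_1(f)}f .
\]
By \eqref{thetab} and $J=0$, we have $\Theta_0(e)=\Theta_1(e)=0$. So \eqref{expand} equals $s^4R(s,\tau)$, with
\[
R=A(\tau)+B(\tau)s+C(\tau)s^2,\qquad\deg A,\ \deg B\leq2,\quad\deg C\leq3 .
\]
Solving \eqref{proj} for $x$ gives a rational map to $X$ from the surface
\[
W_p\colon\quad y^2=R(s,\tau).
\]
Put $\Delta_p=B^2-4AC$, a polynomial in $\tau$ of degree at most 5. If $\Delta_p\neq0$, then $W_p$ is birational to a conic bundle, whose algebra can ramify only at the roots of $\Delta_p$ and at infinity. Thus $r\leq6$.

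\begin{lemma}\label{tower}
Let $\cP_1$ be a $k$-irreducible component of $\cP$ on which $g_0$ is not identically zero. Then $k(\cP_1)$ is a quadratic tower over $k(X\times\AAA^m)$ for some $m$, where the map to $X$ is given by $a$.
\end{lemma}

\begin{proof}
Work where $g_0\neq0$. Having chosen $a$, we choose $b$ on the quadric $q=0$ in $T$. We then choose $f$ on the quadric $q=0$ in $b^\perp\subset T$, and $u$ on the quadric $\Psi_0=0$.

It remains to choose $d$. The equations $\Psi_1=0$ and $J=0$ prescribe $q(b,d)$ and $q(f,d)$. With $l(d)=1$, they confine $d$ to a translate of the 3-dimensional space $\langle b,f\rangle^\perp\subset T$. On this translate $\Psi_2$ is affine linear. Its derivative in the direction $b$ is $2g_0^2-12c(b)=-g_0^2\neq0$. So $\Psi_2=0$ is an affine plane whose direction does not contain $b$. On $\langle b,f\rangle^\perp$ the form $q$ has rank one and radical $\langle b,f\rangle$. Hence the quadratic part $2g_0q(d)$ of $\Psi_3$ is non-zero on this plane, and $\Psi_3=0$ is a conic.

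Each step is a flat fibration in open subsets of affine spaces or of quadrics. So every component dominates a component of the preceding stage, and the lemma follows.
\end{proof}

The last step is where seven variables are needed. In six variables we would have $\langle b,f\rangle^\perp=\langle b,f\rangle$, and the quadratic term would disappear.

We now describe the degenerate members. Let $a,b,f$ be as in Lemma \ref{config}, and let $d$ be general with $l(d)=1$. For $\sigma=\beta b+\varepsilon f+\zeta d$, the form $q$ is divisible by $\zeta$. Completing the square, we can write \eqref{proj} as $\zeta x'^2+c^*$, where
\[
c^*=\varepsilon^2(c_1\beta+c_2\varepsilon)+\beta\zeta(c_3\beta+c_4\varepsilon)+c_5\varepsilon^2\zeta+\zeta^2(c_6\beta+c_7\varepsilon+c_8\zeta).
\]
By Lemma \ref{config}(3), $c_3=3c(b,b,d)-q(b,d)^2$ is non-zero. There is a unique rescaling of $b$ which makes $c_1+c_3=0$. Adding $\mu b$ to $f$ then changes $c_2+c_4$ by $-\mu c_1$, so a unique $\mu$ makes $c_2+c_4=0$. These changes preserve the properties in Lemma \ref{config}.

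Now take $u=f$. Then $\Psi=-4c^*(1,s,s^2)$ is divisible by $s^4$, and
\[
g_0=q(u)=\Theta_0(f)=0,\qquad\Theta_1(f)=-8c_1\neq0 .
\]
So we have a point $p(d)\in\cP$, which depends rationally on $d$ over $\RR$.

\begin{lemma}\label{smooth}
The scheme $\cP$ is smooth at $p(d)$, and $g_0$ does not vanish identically near $p(d)$.
\end{lemma}

\begin{proof}
Keep $a$ and $d$ fixed, and differentiate the equations at $p(d)$ with respect to $b,f,u\in T$.

The differentials of $q(b)$ and $\Psi_0$ involve only $b$. They are non-zero multiples of $q(b,\cdot)$ and $c(b,b,\cdot)$, so they are independent. Now fix $b$. The differentials of $q(b,f)$ and $q(f)$ involve only $f$, and they are independent. Now fix $f$ too. We have $dJ=\Theta_1(f)\,dg_0$. So $dJ$ and $d\Psi_1$ span the same space as $q(b,\cdot)$ and $c(b,b,\cdot)$, and both vanish when $u$ moves in $\langle b,f\rangle$.

When $u$ moves in the direction $f$, the derivative of $\Psi_2$ is $-24c(b,f,f)\neq0$. When $u$ moves in the direction $b$, the derivative of $\Psi_2$ is zero, and that of $\Psi_3$ is
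\[
2g_1^2-24c(b,b,d)-12c(b,f,f)=12c(b,f,f)\neq0,
\]
where we have used $\Psi_2=0$. So the eight differentials are independent.

If $g_0$ vanished near $p(d)$, then so would $q(u)\Theta_0(f)$, because $J=0$. But both factors have non-zero differential on $\cP$, by Lemma \ref{config}(3). For $q(u)$, move $u$ in a direction killed by $q(b,\cdot)$ and $c(b,b,\cdot)$ but not by $q(f,\cdot)$, and correct it by an element of $\langle b,f\rangle$ to preserve $\Psi_2$ and $\Psi_3$. For $\Theta_0(f)$, move $f$ in a direction killed by $q(b,\cdot)$ and $q(f,\cdot)$ but not by $c(b,b,\cdot)$.
\end{proof}

Hence the points $p(d)$ lie on a single $k$-component $\cP_1$, to which Lemma \ref{tower} applies.

\begin{lemma}\label{special}
For general $d$, the surface $W_{p(d)}$ maps birationally to $X\cap\langle a,b,f,d\rangle$, and $\Delta_{p(d)}$ is a cubic with distinct roots. The variety of pairs $(d,\tau)$ with $\Delta_{p(d)}(\tau)=0$ is geometrically irreducible.
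\end{lemma}

\begin{proof}
At $p(d)$ we have $e=b$, so $(\beta,\varepsilon,\zeta)=(1+\tau s^2,s,s^2)$. This parametrises the plane $\langle b,f,d\rangle$ birationally, which gives the first assertion. Since $\varepsilon^2-\beta\zeta=-\tau s^4$, we find
\[
-\tfrac14R=(c_5+c_6-c_1\tau)+(c_7-c_2\tau)s+(c_8+c_6\tau-c_1\tau^2)s^2 .
\]
Thus $\Delta_{p(d)}$ has degree 3.

Now consider the plane $c_1\beta+c_2\varepsilon=(c_6-c_1\tau)\zeta$ in $\langle a,b,f,d\rangle$. It contains $\ell'$. Eliminating $\beta$, we see that its residual conic is
\[
x'^2+(c_5+c_6-c_1\tau)\varepsilon^2+(c_7-c_2\tau)\varepsilon\zeta+(c_8+c_6\tau-c_1\tau^2)\zeta^2=0 .
\]
The coefficients are the same. So, up to a constant factor, $\Delta_{p(d)}$ is the equation of $\mathcal D$ restricted to this pencil of planes. A plane through $\ell'$ which is not contained in $T_a$ determines $d$ modulo $\langle b,f\rangle$. Hence the scheme $\Delta_{p(d)}(\tau)=0$ is an open subset of an $\AAA^2$-bundle over an open subset of $\mathcal D$. It is geometrically integral by Lemma \ref{config}(4), and the remaining assertions follow.
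\end{proof}

We can now finish the proof. Choose a general real $d$ such that the line $\langle a,d\rangle$ meets the oval transversally, and put $p_0=p(d)$. The point $a$ lies on a real line of $X$, so $a\in X(\RR)^0$. The surface $X\cap\langle a,b,f,d\rangle$ therefore has smooth real points on both components of $X(\RR)$. By Lemma \ref{special}, there are two general real points of $W_{p_0}$ of which exactly one maps to the oval. Let $\tau_1,\tau_2$ be their $\tau$-coordinates. For each real $p\in\cP_1$ near $p_0$, the surface $W_p$ has real points $P_1,P_2$ with the same property, in smooth fibres over $\tau_1,\tau_2$.

Let $\theta_1,\theta_2,\theta_3$ be the roots of $\Delta_{p_0}$. The hypersurface $\Delta_p(\tau)=0$ in $\cP_1\times\AAA^1$ is \'etale over $\cP_1$ at the points $(p_0,\theta_i)$, so each of them lies on just one of its components. By Lemma \ref{special}, an irreducible subvariety of the hypersurface passes through all three. So they lie on the same $k$-component $\mathcal T$.

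The maps $\mathcal T\to\cP_1\dashrightarrow X\times\AAA^m$ are dominant and generically finite. Outside a thin set of $k$-points of $X\times\AAA^m$, the fibre of $\mathcal T$ is a single closed point \cite[\S3.3]{Serre}. A thin set can be avoided by imposing non-empty open conditions at finitely many finite places \cite[Theorem 3.5.3]{Serre}. So by Lemma \ref{finite}, the $k$-points outside it are dense in $X(\RR)^0\times\RR^m$. By Lemma \ref{smooth}, there are real points of $\cP_1$ arbitrarily near $p_0$ at which the map to $X\times\AAA^m$ is \'etale.

We therefore obtain a closed point $p\in\cP_1$ with the following properties. Its residue field $K$ is a quadratic tower over $k$, by Lemma \ref{tower}. At some real place $w\mid\nu$ it is as close as we please to $p_0$. Finally, the fibre of $\mathcal T$ over $p$ is a single closed point $\theta\in\AAA^1_K$. Every root of $\Delta_p$ in the real interval between $\tau_1$ and $\tau_2$ is close to one of the $\theta_i$, and so belongs to $\theta$.

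Let $W$ be a smooth projective model of $W_p$ on which $\tau$ and the map to $X$ are morphisms. Then $r(W)\leq6$. Let $D$ be its quaternion algebra. Every element of $\Br W$ is the pull-back of a class $\mathcal A\in\Br K(\tau)$ whose residue at each closed point is either zero or equal to that of $D$ \cite[\S11.3]{CTSk}. Since $D$ pulls back to zero, we may subtract it if necessary and assume that $\mathcal A$ is unramified at $\theta$. Then $\mathcal A$ is unramified along the whole interval between $\tau_1$ and $\tau_2$, and its value in $\Br\RR$ is constant there. So the given element takes the same value at $P_1$ and $P_2$. This proves Lemma \ref{construct}, and with it Theorem \ref{main}.

\end{document}
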